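\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Lim}{\operatorname{Lim}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Finite time blow-up for 2D cubic ZK]{Finite time blow-up in the 2D cubic Zakharov-Kuznetsov equation\\ below twice the ground state mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $H^1$ solution of the 2D cubic Zakharov-Kuznetsov equation with negative energy and mass less than twice that of the ground state blows up in finite time. No decay, symmetry or closeness to the ground state is assumed. The proof has two steps. First, we show that a global solution would converge to a single ground state bubble. This uses a monotonicity formula valid in the whole mass range, a sharp lower bound for the energy in terms of the $L^3$ norm, and a rigidity property of localized weak solutions. Second, we show that such a bubble collapses in finite time. No numerical computation is used.
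\end{abstract}

\maketitle

\section{Introduction}

The equation $\partial_tu+\partial_x(\Delta u+u^2)=0$ was introduced by Zakharov \& Kuznetsov \cite{ZK} as a model for ion-acoustic waves in a magnetized plasma. Together with its versions with other powers, it is a standard multidimensional analogue of the generalized Korteweg-de Vries (gKdV) equation. This paper concerns real solutions of the 2D cubic Zakharov-Kuznetsov (ZK) equation
\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^3)=0,\qquad (x,y)\in\R^2 .
\end{equation}
Data in $H^1$ generate a solution on a maximal forward interval $[0,T)$, and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\nearrow T$ when $T<\infty$; see Linares \& Pastor \cite{LP}. The mass and the energy
$$
M(u)=\int u^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int u^4
$$
are conserved. The scaling $u\mapsto\lambda u(\lambda^3t,\lambda x,\lambda y)$ preserves the equation and the mass, so \eqref{ZK} is $L^2$-critical.

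Let $Q$ be the ground state, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. It gives the solitary wave $Q(x-t,y)$, which has zero energy. Weinstein's inequality \cite{W83}
\begin{equation}\label{GN}
\int f^4\le 2\,\frac{M(f)}{M(Q)}\int|\nabla f|^2
\end{equation}
shows that solutions with $M(u)<M(Q)$ are global, and that $E(u)<0$ forces $M(u)>M(Q)$.

One expects negative energy to imply blow-up in finite time. For the $L^2$-critical Schr\"odinger equation this was recently obtained from a localized virial identity \cite{NLS}, a tool with no direct counterpart for KdV-type equations. For the critical gKdV equation with mass slightly above the threshold, Merle \cite{Me} proved blow-up in finite or infinite time, using the Liouville theorem of Martel \& Merle \cite{MM00}. Finite time blow-up for data decaying on the right is due to Martel \& Merle \cite{MM02}, and Martel, Merle \& Rapha\"el \cite{MMR} described it precisely.

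For \eqref{ZK}, Farah, Holmer, Roudenko \& Yang \cite{FHRY} proved that $H^1$ solutions with $E(u)<0$ and $M(u)\le M(Q)+\alpha_0$ blow up in finite or infinite time, where $\alpha_0$ is a small, non-explicit constant. Bozgan, Ghoul, Masmoudi \& Yang \cite{BGMY} and Chen, Lan \& Yuan \cite{CLY} then proved finite time blow-up, with the exact rate, for non-soliton data $Q+\epsilon_0$ of nonpositive energy. They assume that $\epsilon_0$ is small in $H^1$ and that $\int_{x>0}x^k\epsilon_0^2<1$, with $k=21$ and $k=100$ respectively. Bozgan \cite{Boz} showed that without such decay a continuum of other rates occurs. All of these results are perturbative, and they use spectral properties verified by computer; see also Holmer \& Roudenko \cite{HR}.

We prove the following.

\begin{theorem}[main theorem]\label{T:main}
Let $u$ be an $H^1$ solution of \eqref{ZK} with
\begin{equation}\label{hyp}
E(u)<0\qquad\text{and}\qquad M(u)<2M(Q).
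\end{equation}
Then $u$ blows up in finite time, both forward and backward.
\end{theorem}

Compared with \cite{FHRY}, the infinite time alternative is removed and the smallness assumption is replaced by an explicit range of masses. Compared with \cite{BGMY,CLY}, neither decay nor closeness to $Q$ is required. For instance, the theorem applies to the data $aQ$ for all $1<a<\sqrt2$. We do not treat $E(u)=0$, and we do not settle the case $M(u)\ge2M(Q)$, where several bubbles and, at larger masses, sign-changing solitary waves can appear.

Since $u(-t,-x,y)$ also solves \eqref{ZK}, it suffices to consider forward time. If $T=\infty$, then \eqref{GN} and $E(u)<0$ give
\begin{equation}\label{far}
\int_0^T\|\nabla u(t)\|_{L^2}^2\,dt=\infty .
\end{equation}
Theorem \ref{T:main} therefore follows from the next two propositions.

\begin{proposition}[reduction to a single bubble]\label{P:bubble}
Assume \eqref{hyp} and \eqref{far}. After possibly replacing $u$ by $-u$, there are $C^1$ functions $\lambda(t)>0$, $x(t)$, $y(t)$, defined for $t$ near $T$, such that
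$$
\epsilon(t,x,y)=\lambda(t)\,u\big(t,\lambda(t)x+x(t),\lambda(t)y+y(t)\big)-Q(x,y)
$$
satisfies $\la\epsilon,Q^3\ra=0$, $\la\epsilon,\nabla Q\ra=0$ and
$$
\lambda+\|\nabla\epsilon\|_{L^2}+\|\epsilon\|_{L^2(x>-1/\lambda)}\to0\quad\text{as }t\nearrow T .
$$
\end{proposition}

\begin{proposition}[the bubble collapses in finite time]\label{P:finite}
A solution as in Prop.~\ref{P:bubble} has $T<\infty$.
\end{proposition}

\subsection{Outline}
The proof of Prop.~\ref{P:bubble} follows the plan of \cite{Me,FHRY}: monotonicity produces a localized limit, the conservation of $\int u$ controls its scale, and a rigidity theorem identifies it. Each step needs a different argument here, because $u$ is not close to $Q$.

In \S\ref{S:mono} we show that under \eqref{hyp} the concentrated part of $u$ moves to the right strictly faster than any other part. This gives a monotonicity formula without smallness. In \S\ref{S:seq} we use it to find rescalings $u_n$ of $u$ that are exponentially localized in the limit. In \S\ref{S:L1} we show that the limit has positive integral, by means of the sharp inequality in Lemma \ref{L:L3}. The limit is then a global weak solution with bounded transverse position. It may be singular at some times.

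In \S\ref{S:rigid} we continue the Fourier-Laplace transform of such a solution along the complex level curves of the symbol. This shows that its time differences, in a moving frame, decay faster than any exponential. A Carleman estimate then produces a solitary wave in the closure of its orbit. The scheme is modeled on Rellich-type theorems and on proofs of absence of embedded eigenvalues; see H\"ormander \cite{Ho} and Froese \& Herbst \cite{FH}. For earlier Carleman estimates for ZK see \cite{BIM,CFL}. Prop.~\ref{P:bubble} follows in \S\ref{S:bubble}.

For Prop.~\ref{P:finite} we use the $L^1$-type functional of Martel \& Merle \cite{MM02}, cut off at distance of order one from the bubble. The cutoff removes the need for decay, and its cost is paid by Kato smoothing \cite{Ka} at the $H^1$ level. The required local decay of $\epsilon$ comes from a version of the linear Liouville theorem of \cite{FHRY}, which we deduce from \S\ref{S:rigid}.

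\section{Notation}

We write $z=(x,y)$, $\|f\|_r=\|f\|_{L^r}$, $\la f,g\ra=\int fg$, $f_\pm=\max(\pm f,0)$, and
$$
m(f)=M(f)/M(Q),\qquad \cL=-\Delta+1-3Q^2,\qquad \Lambda f=f+z\cdot\nabla f .
$$
From now on $u$ satisfies \eqref{hyp}, so that $m(u)=2-2\mu$ with $0<\mu<\frac12$. We set
$$
N(t)=\|\nabla u(t)\|_2\gtrsim|E(u)|^{1/2},\qquad\sigma(t)=\int_0^tN^2 .
$$
Since $E(u_+)+E(u_-)<0$, exactly one of $m(u_\pm(t))$ exceeds $1$, and by continuity it is always the same one. Changing the sign of $u$ if necessary, we have
\begin{equation}\label{sign}
1-m(u_-)\ge2\mu,\qquad 0<m(u_+)-1\le(1-2\mu)(1-m(u_-)).
\end{equation}

For $|\theta|\le\frac14$ let $\xi=x+\theta y$. A \emph{slab} is a set $\{\xi_1<\xi<\xi_2\}$. The energy density and the mass flux are
$$
e(u)=\tfrac12|\nabla u|^2-\tfrac14u^4,\qquad j_\theta(u)=-3u_x^2-u_y^2-2\theta u_xu_y+\tfrac32u^4 .
$$
The constants in \S\ref{S:mono} depend on $u$ only through $\mu$. Later constants may depend on $u$.

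\section{Local theory and ground state properties}

The local theory \cite{LP} gives $\|u(t)\|_{H^1}\lesssim\|u(0)\|_{H^1}$ on a time interval depending only on $\|u(0)\|_{H^1}$. It also gives continuous dependence and persistence of regularity, so the computations below may be done on smooth solutions and transferred to $H^1$ in integrated form. For a smooth bounded weight $\Psi(t,\xi)$ with bounded derivatives, and $v=-\Delta u-u^3$, we have
\begin{align}
\frac d{dt}\int\Psi u^2&=\int\Psi_\xi\,j_\theta(u)+\int\big(\Psi_t+(1+\theta^2)\Psi_{\xi\xi\xi}\big)u^2,\label{massid}\\
\frac d{dt}\int\Psi e(u)&=\int\Psi_te(u)+\int\Psi_\xi\big(v(u_{xx}+\theta u_{xy})-\tfrac12v^2\big)+\int\Psi_{\xi\xi}\,v(u_x+\theta u_y).\label{enid}
\end{align}

We use the following classical facts \cite{GNN,Kw,W83,W85}; see also \cite[\S3]{FHRY}.
\begin{itemize}
\item Every positive $H^1$ solution of $-\Delta g+g=g^3$ is a translate of $Q$. The function $Q$ is radially decreasing, all its derivatives are $O(e^{-|z|})$, and $\int Q^4=2M(Q)$.
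\item Equality in \eqref{GN} holds only for multiples of dilates and translates of $Q$.
\item The operator $\cL$ has exactly one negative eigenvalue, which is simple, and $\ker\cL$ is spanned by $Q_x,Q_y$. Moreover $\cL\Lambda Q=-2Q$, $\la\Lambda Q,Q\ra=0$ and $\la\Lambda Q,Q^3\ra>0$.
\item If $f\perp Q^3,Q_x,Q_y$, then $\la\cL f,f\ra\gtrsim\|f\|_{H^1}^2$.
\end{itemize}
Applying \eqref{GN} to $f(bx,y/b)$ and optimizing in $b$, we get, with $m=m(f)$,
\begin{equation}\label{aniso}
2E(f)\ge\|f_x\|_2^2+\|f_y\|_2^2-2m\|f_x\|_2\|f_y\|_2\ge(1-m^2)\|f_y\|_2^2 .
\end{equation}

We need one more inequality that is saturated by $Q$.

\begin{lemma}[sharp $L^3$ bound for the energy]\label{L:L3}
Let $K=\int Q^3$. For all $f\in H^1$,
$$
2E(f)\ge\big(M(Q)-M(f)\big)\Big(\frac1K\int|f|^3\Big)^2 .
$$
\end{lemma}

\begin{proof}
By scaling, it suffices to show that $Q$ minimizes $S=E+\frac12M$ under the constraint $\int|f|^3=K$. Minimizing sequences are bounded because $\|f\|_4^4\lesssim\|f\|_3^3\|\nabla f\|_2$. Rearrangement and the compact embedding $H^1_{\rm rad}\subset L^3\cap L^4$ give a radial nonincreasing minimizer $g\ge0$. It solves
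$$
-\Delta g+g=g^3+\gamma g^2
$$
for some $\gamma\in\R$, so it is smooth, positive and exponentially decaying. By the radial ODE, both $g$ and $Q$ are asymptotic to positive multiples of $|z|^{-1/2}e^{-|z|}$. By minimality, $\cL_g=-\Delta+1-3g^2-2\gamma g$ is nonnegative on $\{g^2\}^\perp$. Pairing the equation with $g$ and with $z\cdot\nabla g$ gives
\begin{equation}\label{poh}
\int g^4=4S(g)-2\gamma K=2M(g)-\tfrac43\gamma K,\qquad E(g)=\tfrac16\gamma K .
\end{equation}
We show that $\gamma=0$, which implies $g=Q$.

\smallskip
\noindent\emph{Claim.} Let $\{f_1,f_2\}=\{g,Q\}$, and suppose that $\{f_1>f_2\}$ is connected. Then $\int f_1^2>\int f_2^2$ and $\int f_1^4>\int f_2^4$ cannot both hold.

We may assume that the set is nonempty, with inner and outer radii $0\le r_1<r_2\le\infty$. Let $b_i=f_1(r_i)$ and $\Phi(b)=\int_0^bs(s-b_1)(s-b_2)\,ds$. Between the two radii, $b_2\le f_2\le f_1\le b_1$. Inside, $b_1\le f_1\le f_2$, and outside, $f_1\le f_2\le b_2$. In each case $\Phi(f_1)\le\Phi(f_2)$. Integrating and using $\int f_1^3=\int f_2^3$ proves the claim.

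\smallskip
Suppose $\gamma>0$. As $S(g)\le\frac12M(Q)$, \eqref{poh} gives $\int g^2<\int Q^2$ and $\int g^4<\int Q^4$. On a component of $\{Q>g\}$, the function $w=Q-g$ satisfies $\cL w<0$. Extended by zero, it therefore has $\la\cL w,w\ra<0$. So there is only one component, contrary to the claim.

Suppose $\gamma<0$. Then $E(g)<0$, so $\int g^2>\int Q^2$, and $\int g^4>\int Q^4$ by \eqref{poh}. On a component $\Omega$ of $\{g>Q\}$ put $\tau=Q/g$. This function is bounded away from zero and satisfies
$$
\operatorname{div}(g^2\nabla\tau)=\tau g^2\big((1-\tau^2)g^2+\gamma g\big).
$$
Let $w=g(\tau^{-3}-1)\mathbf 1_\Omega$. Multiplying the last equation by $\frac97(\tau^{-7}-1)$ and integrating by parts, we find
\begin{align*}
\la\cL_gw,w\ra&=\int_\Omega9\tau^{-8}g^2|\nabla\tau|^2-(\tau^{-3}-1)^2(2g^4+\gamma g^3)\\
&=-\int_\Omega\frac{g^4}{7\tau^6}\Big[14(1-\tau^3)^2-9(1-\tau^2)(1-\tau^7)\Big]+\gamma\int_\Omega\frac{g^3}{\tau^6}\Big[\tfrac97(1-\tau^7)-(1-\tau^3)^2\Big].
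\end{align*}
The second bracket is positive for $0<\tau<1$. So is the first, since it equals
$$
(1-\tau)^3(5+15\tau+39\tau^2+49\tau^3+45\tau^4+27\tau^5+9\tau^6).
$$
Thus $\la\cL_gw,w\ra<0$. Again there is only one component, contrary to the claim.
\end{proof}

\section{The concentrated part of $u$ is the fastest, and monotonicity follows}\label{S:mono}

Fix a time and let $\varrho=|\nabla u|^2+N^2u^2+u^4$, so that $\int\varrho\lesssim N^2$. To \emph{cut} $u$ along a closed set $Z$ means to multiply it by $\min(1,N\operatorname{dist}(z,Z))$ and to restrict the product to the components of $\R^2\setminus Z$. This changes the integrals of $N^2u^2$, $|\nabla u|^2$, $e$ and $j_\theta$ over any union of components by $O(\err Z)$, where
$$
\err Z=\int_{\operatorname{dist}(z,Z)\le1/N}\varrho .
$$

\begin{lemma}[concentration]\label{L:ball}
There is $R_0$ such that, for each $t$, some disc $B(t)$ of radius $R_0/N(t)$ carries mass at least $(1-\frac\mu2)M(Q)$.
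\end{lemma}

\begin{proof}
By averaging, some translate $Z$ of the square grid of side $R/N$ has $\err Z\lesssim N^2/R$. Cutting along it gives pieces $f_k$ with $\sum E(f_k)\lesssim N^2/R$ and, for large $R$, $\sum\|\nabla f_k\|_2^2\ge N^2/2$. By \eqref{GN}, some piece has $m(f_k)\ge1-C/R$.
\end{proof}

The center of $B(t)$ is denoted by $\bar z(t)$. The mass outside $B(t)$ is at most $(1-\frac32\mu)M(Q)$.

\begin{lemma}[comparison of speeds]\label{L:speed}
There are $c>0$ and $0<\theta_0\le\frac14$ such that the following holds for $|\theta|\le\theta_0$. Let $I_0,I_1$ be disjoint slabs, with $I_0$ containing the $1/N$-neighborhood of $B(t)$, and let $\cE=\err\partial I_0+\err\partial I_1$. Then
$$
\int_{I_0}j_\theta\ge cN^2-C\cE,\qquad
\int_{I_0}u^2\int_{I_1}j_\theta\le\Big(\int_{I_0}j_\theta-cN^2\Big)\int_{I_1}u^2+C\cE .
$$
\end{lemma}

\begin{proof}
Cut $u$ along $\partial I_0\cup\partial I_1$. Let $f_0,f_1,f_2$ be the parts in $I_0$, in $I_1$ and in the rest of the plane. Write $m_i=m(f_i)$, $E_i=E(f_i)$ and
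$$
J_i=\int j_0(f_i)=2\|\partial_yf_i\|_2^2-6E_i .
$$
We have $\sum E_i\le C\cE$. For $i=1,2$ we have $m_i\le1-\mu$, hence $2E_i\ge\mu\|\nabla f_i\|_2^2$. By \eqref{aniso}, $2E_0\ge\frac12\|\partial_xf_0\|_2^2-7\|\partial_yf_0\|_2^2$. It follows that $N^2\lesssim\|\partial_yf_0\|_2^2+\cE$, and therefore
\begin{equation}\label{J0}
J_0\ge c_0N^2-C\cE .
\end{equation}

Next, \eqref{aniso} gives $(1-m_i^2)J_i\le(6m_i^2-2)E_i$, and $6m^2-2-2m(1+m)$ has the sign of $m-1$. For $i=1$ this yields
$$
(1-m_1)J_1\le2m_1E_1\le-2m_1E_0+C\cE .
$$
If $E_0\ge0$, then $J_1\le C\cE$. If $E_0<0$, then $m_0>1$, and the case $i=0$ yields
$$
-2m_0E_0\le(m_0-1)J_0\le(1-2\mu)(1-m_1)J_0,
$$
because $m_0+m_1\le2-2\mu$. In both cases, using \eqref{J0},
$$
m_0J_1\le(1-2\mu)m_1J_0+C\cE\le m_1(J_0-2\mu c_0N^2)+C\cE .
$$
Take $c=\mu c_0$ and $\theta_0$ small. Since $|j_\theta-j_0|\le|\theta||\nabla u|^2$, the first assertion follows, and so does the second when $m_1\ge\frac16$. When $m_1<\frac16$, \eqref{GN} gives $\int j_\theta(f_1)\le0$, and the second assertion follows from the first.
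\end{proof}

Let $\cM_\theta(t,r)$ be the mass of $u(t)$ in the half-plane $\{\xi>\xi(\bar z(t))+r\}$.

\begin{lemma}[monotonicity]\label{L:mono}
There are $\eta,R_1>0$ with the following property. Let $|\theta|\le\theta_0$, and let $h(t)$ be continuous and piecewise $C^1$ on an interval, with $Nh\ge R_1$ and $|h'|\le\eta N^2$. Then there is a path $X(t)$ with
\begin{equation}\label{path}
|X-\xi(\bar z)|\le h,\qquad cN^2\le X'\le CN^2 .
\end{equation}
Moreover, for $t_1<t_2$,
\begin{align}
\cM_\theta(t_2,5h(t_2))&\le\cM_\theta(t_1,h(t_1))+C\int_{t_1}^{t_2}Nh^{-2}dt,\label{right}\\
\cM_\theta(t_2,-h(t_2))&\le\cM_\theta(t_1,-5h(t_1))+C\int_{t_1}^{t_2}Nh^{-2}dt.\label{left}
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi$ be smooth and odd, with $\Phi'$ nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+\frac\mu2$. As in Huber's robust mean, define $X$ by
\begin{equation}\label{huber}
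\int\Phi\Big(\frac{\xi-X}h\Big)u^2=0 .
\end{equation}
A root exists by continuity. At any root, the $u^2$-weighted average of $\Phi$ over $B(t)$ has modulus at most $(1+\frac\mu2)(1-\frac32\mu)/(1-\frac\mu2)\le1-\frac\mu2$. Hence, for large $R_1$, the weight $\omega_0=\Phi'((\xi-X)/h)$ equals $1$ on the $1/N$-neighborhood of $B(t)$. In particular the root is unique and piecewise $C^1$. Differentiating \eqref{huber} with \eqref{massid} gives
\begin{equation}\label{Xprime}
X'\int\omega_0u^2=\int\omega_0j_\theta+O\big((\eta+R_1^{-2})N^2\big).
\end{equation}

Let $\psi_*$ increase smoothly from $0$ to $1$, with $\psi_*'\le1$ unimodal and supported in $[-1,1]$. Put $\Psi=\psi_*((\xi-X)/h\mp3)$ and $\omega_1=h\Psi_\xi$. Apply Lemma \ref{L:speed} to $I_i=\{\omega_i>\tau_i\}$ and integrate over $0<\tau_0,\tau_1<1$. Each $\omega_i$ is $C/h$-Lipschitz, so the integral of $\cE$ is $O(N/h)$. For $\eta$ small and $R_1$ large, \eqref{Xprime} then gives \eqref{path} and
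$$
\int\omega_1j_\theta\le(X'-c'N^2)\int\omega_1u^2+CN/h,
$$
with $c'>0$ independent of $\eta$. If $4\eta\le c'$, then \eqref{massid} gives
$$
h\,\frac d{dt}\int\Psi u^2\le\int\omega_1\big(j_\theta-X'u^2+4|h'|u^2\big)+Ch^{-2}\le CN/h .
$$
The two choices of sign give \eqref{right} and \eqref{left}.
\end{proof}

We also need the usual smoothing estimates in regions of small mass.

\begin{lemma}[regions of small mass]\label{L:outer}
There is $m_*>0$ with the following property. Suppose that $\Psi_\xi=\omega^2$, where $\omega$ is smooth and supported in the closure of a slab $\Sigma(t)$ of width at least $\frac12$, and that $\int_\Sigma u^2\le m_*$. Then
\begin{equation}\label{O1}
\frac d{dt}\int\Psi u^2\le\int\Psi_tu^2-\frac12\int\omega^2|\nabla u|^2+C\int(\omega_\xi^2+|\omega\omega_{\xi\xi}|)u^2 .
\end{equation}
If moreover $\Psi=\psi(\xi-X(t))$, where $\psi$ increases from $0$ to $1$ and $X'\ge0$, then
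\begin{equation}\label{O2}
\frac d{dt}\int\Psi e(u)\le-\frac{X'}4\int\omega^2|\nabla u|^2+C_\psi\int_\Sigma\big(|\nabla u|^2+(1+X')u^2\big).
\end{equation}
In this case, if $\chi^2$ is $\Psi$ or $1-\Psi$ and vanishes on $B(t)$, then
\begin{equation}\label{O3}
\int\chi^2e(u)\ge c\int\chi^2|\nabla u|^2-C_\psi .
\end{equation}
\end{lemma}

\begin{proof}
The Sobolev inequality $\|f\|_2\lesssim\|\nabla f\|_1$ applied to $\omega u^2$ gives
\begin{equation}\label{wGN}
\int\omega^2u^4\lesssim m_*\int\big(\omega^2|\nabla u|^2+\omega_\xi^2u^2\big),
\end{equation}
and \eqref{O1} follows from \eqref{massid}. Applied to $\omega u^3$, it gives
$$
\|\omega u^3\|_2\le Cm_*^{1/2}\|\omega u\nabla u\|_2+C_\psi\|u\|_{H^1(\Sigma)} .
$$
Also $3\|\omega u\nabla u\|_2^2=-\int\omega u^3(\omega\Delta u+2\nabla\omega\cdot\nabla u)$. With $f=\omega u$, we obtain
$$
\|\omega v+\Delta f\|_2\le Cm_*\|\Delta f\|_2+C_\psi\|u\|_{H^1(\Sigma)} .
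$$
Since $-\int\Delta f\,(f_{xx}+\theta f_{xy})\le\frac18\|\Delta f\|_2^2$, the last two integrals in \eqref{enid} add up to at most $C_\psi\|u\|_{H^1(\Sigma)}^2$. The first is handled by \eqref{wGN}, and this proves \eqref{O2}. For \eqref{O3}, write $\chi^2u^4=(\chi u)^4+\Psi(1-\Psi)u^4$. The functions $\chi$ and $\sqrt{\Psi(1-\Psi)}$ are Lipschitz. Apply \eqref{GN} to the first term, where $m(\chi u)\le1-\mu$, and \eqref{wGN} to the second.
\end{proof}

\section{The renormalized sequence $u_n$ and its exponential decay}\label{S:seq}

From now on we assume \eqref{far}. The mass that travels with the concentrated part is
\begin{equation}\label{Mstar}
M_*=\sup_{r>0}\ \limsup_{t\nearrow T}\cM_0(t,-r),\qquad 0<M_*<2M(Q).
\end{equation}
The main task is to prove that $M_*=M(Q)$.

Let $t_n$ maximize $N(t)^{-1}-n^{-2}(\sigma(t)-n^2)^2$, and put $\lambda_n=1/N(t_n)\lesssim1$. The maximum is positive, so $n^{-2}(\sigma(t_n)-n^2)^2\le\lambda_n$. Hence $t_n\to T$, and
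\begin{equation}\label{peak}
N(t)^{-1}\le2\lambda_n+2n^{-2}(\sigma(t)-\sigma(t_n))^2\qquad\text{for all }t\in[0,T).
\end{equation}
Define
$$
u_n(t,z)=\lambda_nu\big(t_n+\lambda_n^3t,\ \bar z(t_n)+\lambda_nz\big),\qquad N_n=\|\nabla u_n\|_2 .
$$
We often use $\sigma=\int_0^tN_n^2$ as the time variable of $u_n$. We have $N_n(0)=1$. For each $S$ and large $n$, the solution $u_n$ is defined for $|\sigma|\le S$, and $N_n\ge\frac13$ there by \eqref{peak}.

Lemma \ref{L:mono}, applied to $u_n$ with $h=3R_1$ and $\theta=0,\pm\theta_0$, gives paths $X_n^0,X_n^\pm$ whose $\sigma$-derivatives lie in a fixed interval $[c_1,C]$, $c_1>0$. Define $z_n=(x_n,y_n)$ by $x_n\pm\theta_0y_n=X_n^\pm$. This point is within $O(1)$ of the disc of Lemma \ref{L:ball}. Write
$$
\Lim A_n=\sup_S\ \limsup_{n\to\infty}\ \sup_{|\sigma|\le S}A_n(\sigma),
$$
and set
$$
\cN_\pm(r)=\Lim\int_{x\pm\theta_0y>X_n^\pm+r}u_n^2,\qquad \cN_0(r)=\Lim\Big(M_*-\int_{x>X_n^0-r}u_n^2\Big).
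$$
By \eqref{Mstar}, for all $r'>r>0$,
\begin{equation}\label{strip}
\Lim\int_{x>X_n^0-r'}u_n^2\le M_*,\qquad\text{and so}\qquad\Lim\int_{-r'<x-X_n^0<-r}u_n^2\le\cN_0(r).
\end{equation}

\begin{lemma}[exponential decay]\label{L:decay}
We have $\cN_\pm(r)+\cN_0(r)\lesssim e^{-cr}$ for $r>0$.
\end{lemma}

\begin{proof}
We first show that these quantities are $O(1/r)$. Let $\tau_n$ be any times with $|\sigma(\tau_n)-\sigma(t_n)|\le S\lambda_n$, and let $D(t)=|\sigma(t)-\sigma(\tau_n)|$. For large $n$, \eqref{peak} and $N\gtrsim1$ give
$$
N^{-1}\le3\lambda_n+C\min(1,D^2/n^2).
$$
Thus $h=R\lambda_n+\eta D$ is allowed in Lemma \ref{L:mono} on $[0,T)$ when $R\ge3R_1$ and $n$ is large, and
$$
\int_0^TNh^{-2}dt=\int N^{-1}h^{-2}d\sigma\lesssim R^{-1}+n^{-1}.
$$
Apply \eqref{right} on $[0,\tau_n]$, noting that $h(0)\to\infty$. Apply \eqref{left} on $[\tau_n,t]$ and let $t\nearrow T$. We get
$$
\cM_{\pm\theta_0}(\tau_n,5R\lambda_n)\le C/R+o(1),\qquad M_*\le\cM_0(\tau_n,-5R\lambda_n)+C/R+o(1),
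$$
which is the $O(1/r)$ bound.

Fix a smooth $\psi$ increasing from $0$ to $1$, with $\sqrt{\psi'}$ smooth, supported in $[0,1]$ and positive on $(0,1)$. For $r$ large and $\sigma_0$ bounded, apply \eqref{O1} to $u_n$ with
$$
\Psi=\psi\Big(\frac{\xi-X_n^\pm-r}h\Big),\qquad h=L+c_1|\sigma-\sigma_0| .
$$
Then $\Psi_t\le0$, the last term of \eqref{O1} is at most $Ch^{-3}(\cN_\pm(r)+o(1))$, and $\int h^{-3}dt\lesssim L^{-2}$. Integrate over $[\sigma_0-S',\sigma_0]$. At the left endpoint,
$$
\int\Psi u_n^2\le M(u)\psi(h^{-1/2})+\cN_\pm(h^{1/2})+o(1),
$$
which tends to $0$ as $n\to\infty$ and then $S'\to\infty$. Hence $\cN_\pm(r+L)\le CL^{-2}\cN_\pm(r)$.

For $\cN_0$, use $\Psi=\psi(1+(x-X_n^0+r)/h)$ on $[\sigma_0,\sigma_0+S']$ and bound the error by \eqref{strip}. At the right endpoint $\int\Psi u_n^2\to M_*$ in the same double limit, so $\cN_0(r+L)\le CL^{-2}\cN_0(r)$. Take $L$ large and iterate.
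\end{proof}

The three lines in the definition of $\cN_\pm,\cN_0$ bound a triangle of diameter $O(1+r)$ around $z_n$. So there is $\delta>0$ such that, for all $r'>r>0$,
\begin{equation}\label{annulus}
\Lim\int_{r<|z-z_n|<r'}u_n^2+\Lim\Big|M_*-\int_{|z-z_n|<r}u_n^2\Big|\lesssim e^{-4\delta r}.
\end{equation}

\section{Control of the time scale via the integral of $u_n$,\\ and extraction of a localized weak solution}\label{S:L1}

\begin{lemma}[sign of the cubic integral]\label{L:cubic}
There are $c,r_0>0$ such that, for $r\ge r_0$, $|\sigma|\le S$ and $n\ge n(r,S)$,
$$
\int_{|z-z_n|<r}u_n^3\ge cN_n .
$$
\end{lemma}

\begin{proof}
Some circle with center $z_n$ and radius in $[r+3,2r]$ has $\err\lesssim N_n^2/r$. Cut $u_n$ along it, and let $f$ be the inner part. The outer part has nonnegative energy, so $E(f)\lesssim N_n^2/r$. Let $K_\pm=\int f_\pm^3$. Lemma \ref{L:L3} for $f_+$ and $f_-$, together with $m(f_\pm)\le m((u_n)_\pm)$ and \eqref{sign}, gives
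$$
K_-^2-(1-2\mu)K_+^2\le CN_n^2/r .
$$
H\"older's inequality on the disc of Lemma \ref{L:ball} gives $K_++K_-\gtrsim N_n$. Thus $\int f^3=K_+-K_-\gtrsim N_n$ for large $r$. Finally, for any set $A$,
\begin{equation}\label{cubicA}
\int_A|u_n|^3\lesssim N_n\|u_n\|_{L^2(A)},
\end{equation}
so by \eqref{annulus} the part of $\int f^3$ outside the radius $r$ is $O(N_ne^{-2\delta r})$.
\end{proof}

\begin{lemma}[control of the time scale and of the transverse position]\label{L:time}
There are a subsequence and a constant $L$ such that, for each $k\in\R$ and large $n$, the solution $u_n$ exists for $k\le t\le k+1$, satisfies $|y_n|\le L$ there, and $\int_k^{k+1}N_n^2\,dt\le L$.
\end{lemma}

\begin{proof}
In the variable $\sigma$,
$$
\partial_\sigma u_n+N_n^{-2}\partial_x\Delta u_n+\partial_xF_n=0,\qquad F_n=N_n^{-2}u_n^3,\qquad\|F_n\|_2\lesssim1 .
$$
Along a subsequence, and locally uniformly in $\sigma$, we have $u_n\rightharpoonup\tilde u$ weakly in $L^2$ and $z_n\to\tilde z=(\tilde x,\tilde y)$, with $\tilde x'\ge c_1$. Also $F_n\rightharpoonup F$, $N_n^{-1}\rightharpoonup a$ and $N_n^{-2}\rightharpoonup b$ in the weak-$*$ sense, where $a^2\le b\le9$. The local theory near $t=0$ shows that $a\not\equiv0$. The limit solves $\partial_\sigma\tilde u+b\,\partial_x\Delta\tilde u+\partial_xF=0$. By \eqref{annulus}, \eqref{cubicA} and Lemma \ref{L:cubic}, for a.e.\ $\sigma$,
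\begin{equation}\label{Fbounds}
\|e^{\delta|z-\tilde z|}\tilde u\|_2\lesssim1,\qquad\int e^{\delta|z-\tilde z|}|F|\lesssim a,\qquad\int F\gtrsim a .
\end{equation}

For small real $p$ let $A(\sigma,p)=e^{-p^3\int_0^\sigma b}\int e^{px}\tilde u$. Then
$$
\partial_\sigma A=p\,e^{-p^3\int_0^\sigma b}\int e^{px}F,
$$
and the last integral is nonnegative by \eqref{Fbounds}. Moreover $|A|\lesssim e^{p\tilde x+9|p|^3|\sigma|}\to0$ as $p\sigma\to-\infty$. So $A\ge0$ for small $p$ of either sign.

The number $I=A(\sigma,0)=\int\tilde u$ is independent of $\sigma$. If $I=0$, then $p=0$ is a minimum of $A$, and $\int x\tilde u=0$ for all $\sigma$. This contradicts $\partial_\sigma\int x\tilde u=\int F\gtrsim a$. Therefore $I>0$.

Now $\int y\tilde u=I\tilde y+O(1)$ is constant, so $\tilde y$ is bounded. Similarly $\int x\tilde u=I\tilde x+O(1)$ has derivative $O(a)$, so $\int_\sigma^{\sigma+L}a\gtrsim L$ for large $L$, uniformly in $\sigma$. Hence $\int_\sigma^{\sigma+L}b\ge2$ for large $L$. Since $dt=N_n^{-2}d\sigma$, the lemma follows.
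\end{proof}

Let $X:\R\to\R$ be Lipschitz and let $d(t,z)=|z-(X(t),0)|$. We say that a weakly continuous function $U:\R\to L^2$ is \emph{localized along $X$} if, for some $\delta,C>0$ and all $t$,
\begin{equation}\label{loc}
\|e^{\delta d}U(t)\|_2+\|\nabla U(t)\|_{L^2(d>C)}+\int_t^{t+1}\|e^{\delta d}\nabla U\|_2^2\le C .
\end{equation}
Let $\mathcal K$ be the set of pairs $(U,X)$ such that $U$ solves \eqref{ZK} in distributions and, with fixed constants,
\begin{enumerate}
\item $X(0)=0$, $|X'|\le C$, and $X(t)-X(t')\ge c(t-t')-C$ for $t>t'$;
\item \eqref{loc} holds, and $M(U(t))=M_*$ for a.e.\ $t$;
\item each unit time interval contains an interval of length $c$ on which $\|\nabla U\|_2\le C$.
\end{enumerate}
We give $\mathcal K$ the topology of locally uniform convergence in time, with the weak topology on $L^2$.

\begin{lemma}[localized weak solutions]\label{L:K}
For suitable constants, $\mathcal K$ is nonempty, compact and metrizable. It is invariant under the continuous shifts
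$$
(U,X)\mapsto\big(U(t+\tau,x+X(\tau),y),\ X(t+\tau)-X(\tau)\big).
$$
\end{lemma}

\begin{proof}
Consider a sequence of solutions that is bounded in $L^\infty_tL^2\cap L^2_tH^1$ locally in time. It is locally bounded in $L^4(\R^3)$, and by the Aubin-Lions lemma it is precompact in $L^2_{\rm loc}(\R^3)$, hence in $L^3_{\rm loc}(\R^3)$. So its limits are solutions. This gives compactness, and the invariance is clear.

By Lemma \ref{L:time} the same remark applies to $u_n$. Let $U$ be a limit, and let $X$ be a limit of the piecewise linear interpolations of $x_n(t)-x_n(0)$ at integer $t$. Property (1), the value of the mass and the first bound in \eqref{loc} follow from Lemma \ref{L:time} and \eqref{annulus}. Each unit interval contains a time with $N_n^2\le L$, which we call good. So (3) follows from the local theory.

For the gradient bounds take $r$ large and use the weights $\Psi=\psi(\xi-X_n^\pm-r)$ and $\Psi=\psi(x-X_n^0+r+1)$. Integrating \eqref{O1} over a unit interval and using Lemma \ref{L:decay} and \eqref{strip}, we get $\iint\Psi_\xi|\nabla u_n|^2\le Ce^{-cr}+o(1)$. Summing over $r\in\frac12\mathbb N$ gives the third bound in \eqref{loc}, with a smaller $\delta$. For one fixed $r$, \eqref{O2} gives $\frac d{dt}\int\Psi e(u_n)\lesssim N_n^2$. For the first two weights, integration from an earlier good time bounds $\int\Psi e(u_n)$ from above. For the third, integration up to a later good time and conservation of energy bound $\int(1-\Psi)e(u_n)$ from above. The second bound in \eqref{loc} now follows from \eqref{O3}.
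\end{proof}

\section{Rigidity of localized solutions, via analytic continuation\\ and a Carleman estimate}\label{S:rigid}

In this section we work in a frame moving with speed one, with equations of the form
\begin{equation}\label{lin}
\partial_t\phi+\partial_x(\Delta\phi-\phi+V\phi)=0 .
\end{equation}

\begin{lemma}[Carleman estimate]\label{L:carl}
Let $0<\nu\le\frac14$, $\varphi(y)=A(y+e^{-2\nu y})$ and $\gamma=\sqrt{\varphi''}$. Let $w(t,x,y)$ vanish for $y\le0$, with $w_y\in L^2(\R^3)$ and $e^{by}w\in L^2(\R^3)$ for all $b$. Suppose that
$$
w_{yy}+\mathcal Aw+Vw=g,\qquad\|e^{2\nu y}V\|_{L^\infty_{tx}L^2_{y>0}}\le C_0,
$$
where $\mathcal A$ is a Fourier multiplier in $(t,x)$ with an a.e.\ finite complex symbol. Then, for $A\ge A_0(\nu,C_0)$,
$$
\|\gamma^2e^\varphi w\|_{L^2(\R^3)}+\|\gamma e^\varphi w_y\|_{L^2(\R^3)}\le4\|e^\varphi g\|_{L^2(\R^3)} .
$$
\end{lemma}

\begin{proof}
For a function $v(y)$ supported in $y\ge0$ and $\beta\in\mathbb C$, expanding the square gives $\|e^\varphi(v'-\beta v)\|_2\ge\|\gamma e^\varphi v\|_2$. The same holds with $\gamma e^\varphi$ in place of $e^\varphi$, since $\log\gamma$ is affine. After the Fourier transform in $(t,x)$, we can factor $\partial_y^2+\mathcal A=(\partial_y-\beta)(\partial_y+\beta)$, in either order. So each of the two norms on the left is at most $\|e^\varphi(g-Vw)\|_2$.

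For $A\ge1$ the function $\gamma^3e^{2\varphi}$ increases on $y\ge0$, so $\sup_y\gamma^3e^{2\varphi}|w|^2\le2\int\gamma^3e^{2\varphi}|w||w_y|\,dy$. Therefore $\|e^\varphi Vw\|_2$ is finite, and
$$
\|e^\varphi Vw\|_2^2\lesssim A^{-3/2}\|\gamma^2e^\varphi w\|_2\|\gamma e^\varphi w_y\|_2 .
$$
This term is absorbed for large $A$.
\end{proof}

In the rest of this section, $\chi(y)$ is smooth, equal to $0$ for $y\le0$ and to $1$ for $y\ge1$.

\begin{lemma}[unique continuation from a half-plane]\label{L:UC}
Let $\phi$ solve \eqref{lin} on a bounded open time interval $I$, with $V\in L^\infty_{tx}L^2_y$ and $e^{\kappa x}\phi,\ e^{\kappa x}\phi_y\in L^2(I\times\R^2)$ for some $\kappa>0$. If $\phi=0$ for $y>y_0$, then $\phi=0$.
\end{lemma}

\begin{proof}
Fix a compact interval $I'\subset I$ and $L>1$. Let $\alpha(t)$ be smooth, equal to $y_0-L$ on $I'$ and to $y_0$ near the ends of $I$. The function $w=\chi(y)e^{\kappa x}\phi(t,x,y+\alpha(t))$ has compact support in $(t,y)$. The operator $D=\partial_x-\kappa$ has a bounded inverse on $L^2$, and
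$$
w_{yy}+(D^{-1}\partial_t+D^2-1)w+\tilde Vw=\alpha'D^{-1}w_y+g_0 .
$$
Here $\tilde V$ is the shifted potential, restricted to a bounded range of $y$, and $g_0\in L^2$ is supported in $0\le y\le1$. Apply Lemma \ref{L:carl}. Since $\gamma\gtrsim A^{1/2}$ on the support of $w$, the term $\alpha'D^{-1}w_y$ is absorbed. Letting $A\to\infty$ gives $w=0$ for $y>1$. Since $I'$ and $L$ are arbitrary, $\phi=0$.
\end{proof}

\begin{proposition}[rigidity]\label{P:rigid}
Let $W$ be localized along $X$, with $X(0)=0$, and solve
$$
\partial_tW+\partial_x(\Delta W-W+H)=0,
$$
where either $H=W^3$, or $H=3Q^2W$ and $X\equiv0$. Suppose that there are times $0=t_0<t_1<\cdots\to\infty$ with
\begin{equation}\label{sub}
\sup_k|X(t_k+t)-X(t_k)|=o(|t|)\qquad\text{as }|t|\to\infty .
\end{equation}
Then there are $y_0$ and times $\tau_n$ such that, for all $L>0$ and all rational $h\in(0,1]$,
$$
\int_{\tau_n-L}^{\tau_n+L}\int_{y>y_0}|W(t+h)-W(t)|^2\,dz\,dt\to0 .
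$$
\end{proposition}

\begin{proof}
Let $\phi$ denote either $W$ or $\phi^h=W(t+h)-W(t)$, $0<h\le1$. It solves \eqref{lin}, where $V$ is $3Q^2$ or a quadratic form in $W(t)$ and $W(t+h)$. By \eqref{loc}, $F=V\phi$ is bounded in $L^{4/3}([t,t+1]\times\R^2)$ uniformly in $t$. For a large $R$, $W(t)$ is bounded in $L^r(d>R)$ for $2\le r<\infty$. Interpolating with the exponential decay, and decreasing $\delta$, we obtain
\begin{equation}\label{Vb}
\|e^{\delta d}V\|_{L^\infty_tL^4(d>R)}+\|e^{\delta y}V\|_{L^\infty_{tx}L^2_{y>R}}<\infty .
\end{equation}
For the second norm we used $\int_{y>R}e^{2\delta y}W^4dy\le4\iint_{y>R}e^{2\delta y}|W|^3|W_x|$.

\smallskip
\noindent\emph{Step 1. The transform and its regular points.}
Write $f_k(t,x,y)=f(t+t_k,x+X(t_k),y)$. Let $K(\phi)$ be the set of $a\in\R^2$ such that
$$
\sup_k\|e^{a\cdot z-\varepsilon|t|}\phi_k\|_{L^2(\R^3)}<\infty\qquad\text{for all }\varepsilon>0 .
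$$
Define $K(F)$ in the same way with $L^{4/3}(\R^3)$. Both sets are convex. By \eqref{sub}, the region $d\le R$ contributes a finite amount for every $a$. So \eqref{loc}, \eqref{Vb} and H\"older's inequality give
\begin{equation}\label{gain}
B(0,\delta)\subset K(\phi),\qquad K(\phi)+B(0,\delta)\subset K(F).
\end{equation}

For $\zeta=(p,q)\in\mathbb C^2$ let $\hat f(t,\zeta)=\int e^{\zeta\cdot z}f\,dz$ and
$$
P(\zeta)=p(p^2+q^2-1),\qquad\mathcal T=\{\zeta:\re\zeta\in\operatorname{int}K(F)\}.
$$
For $\zeta\in\mathcal T$ with $\pm\re P>0$, define
\begin{equation}\label{Gdef}
\cG_k(t,\zeta)=p\int_{\pm\infty}^te^{(t-t')P}\hat F_k(t',\zeta)\,dt',\qquad G_k(\zeta)=\cG_k(0,\zeta).
\end{equation}
These functions are holomorphic in $\zeta$ and locally bounded uniformly in $k$. We have
\begin{equation}\label{Gt}
\cG_k(t,\zeta)=e^{tP}G_k(\zeta)+p\int_0^te^{(t-t')P}\hat F_k(t',\zeta)\,dt',
\end{equation}
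and the last term is holomorphic on all of $\mathcal T$.

Call a point of $\mathcal T$ \emph{regular} if the $G_k$ extend holomorphically to a common neighborhood of it, with a common bound. The extensions are unique, since $\{\re P=0\}$ is nowhere dense, and they extend $\cG_k$ through \eqref{Gt}. For $|\re\zeta|<\delta$, the function $\hat\phi_k$ solves $\partial_t\hat\phi_k=P\hat\phi_k+p\hat F_k$ and grows subexponentially in $t$. Hence $\cG_k=\hat\phi_k$ there, and these points are regular.

\smallskip
\noindent\emph{Claim 1.} Let a continuous path in $\mathcal T$ lie in a level set of $P$ and avoid $\{\nabla P=0\}$. If one of its points is regular, then all are.

This is Hartogs' argument. The regular set is open, so consider a point of the path that is a limit of regular points of the path. Take holomorphic coordinates $(P,w)$ near it, in which it is $(P_0,w_1)$. Choose $r_1>0$ and a regular point $(P_0,w_0)$ with $|w_1-w_0|<r_1/4$, such that $\{P_0\}\times\{|w-w_0|\le r_1\}$ lies in the chart. Expand $G_k=\sum_jg_{kj}(P)(w-w_0)^j$. On a small disc around $P_0$, the functions
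$$
v_j(P)=j^{-1}\log^+\sup_k\big(r_1^j|g_{kj}(P)|\big),\qquad j\ge1,
$$
are uniformly bounded and satisfy the sub-mean value inequality. By Cauchy's estimates, $v_j(P)\to0$ when $\re P\ne0$. So $v_j\to0$ in $L^1$, and then uniformly on a smaller disc. There the series converge for $|w-w_0|\le r_1/2$, with a bound uniform in $k$. This proves Claim 1.

\smallskip
Let $\Gamma=\{a=(a_x,a_y):|a_y|<\sqrt3\,a_x\}$. For real $b=(b_x,b_y)$,
\begin{equation}\label{ReP}
\re P(a+ib)=P(a)-(3a_xb_x^2+2a_yb_xb_y+a_xb_y^2),
\end{equation}
and the quadratic form in parentheses is positive definite for $a\in\Gamma$.

\smallskip
\noindent\emph{Claim 2.} Let $a\in\pm\Gamma$ be an interior point of $K(F)$, and suppose that all $\zeta$ with $\re\zeta$ in the segment $[0,a]$ are regular. Then $a\in K(\phi)$.

Choose $0<\tau_0<1$ with $|\tau_0a|<\delta$, and let $\zeta=\tau a+ib$ with $\tau_0\le\tau\le1$. For large $b_0$, \eqref{ReP} bounds the norm of the kernel of \eqref{Gdef} in $L^4(|b|>b_0)$ by $C|t-t'|^{-3/4}e^{-|t-t'|}$. On $|b|>b_0$ we apply the Hausdorff-Young inequality in $z$ and the Hardy-Littlewood-Sobolev inequality in $t$. On $|b|\le b_0$ we have $|\cG_k|\le C_\varepsilon e^{\varepsilon|t|}$. This follows from \eqref{Gdef} if $|\re P|\ge\varepsilon$, and from \eqref{Gt}, regularity and compactness otherwise. Thus $e^{-2\varepsilon|t|}\cG_k(t,\tau a+ib)$ is bounded in $L^2(dt\,db)$, uniformly in $k$ and $\tau$. Since $\cG_k$ is holomorphic and equals $\hat\phi_k$ for $\tau$ near $\tau_0$, the Paley-Wiener theorem for a strip proves Claim 2.

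\smallskip
By \eqref{ReP}, $\re P\ne0$ over the sectors $\{a\in\pm\Gamma:|a|<1\}$. Using Claim 2 and \eqref{gain} in steps of length $\delta/2$, we see that $K(W)$ contains both sectors. By convexity it contains $B(0,\sqrt3/2)$. If $H=W^3$, H\"older's inequality with the $L^{20}$ bound for $W$ in $d>R$ gives $\frac43K(W)\subset K(H)$. If $H=3Q^2W$, then $B(0,2)\subset K(H)$. In all cases, for $W$ and for $\phi^h$,
\begin{equation}\label{disc}
B(0,2/\sqrt3)\subset K(F).
\end{equation}

\noindent\emph{Step 2. The critical points $(0,\pm1)$ of $P$ are regular for $\phi^h$.}
We treat $(0,1)$, and first consider the functions $G_k$ of $W$. By Claim 1 on the line $p=0$, all points $(0,q)$ with $|q-1|=\frac1{10}$ are regular. So are the points $(p,q)$ with $q$ on this circle and $|p|\le p_0$, for some $p_0>0$. For $j\ge0$ set
$$
A_j(t,p)=\oint_{|q-1|=1/10}q^je^{tP}G_0\,dq=\sum_{l\ge0}A_{jl}(t)p^l .
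$$
Since $p$ divides $P$, the difference $A_{jl}(t)-A_{jl}(0)$ is a finite linear combination of terms $t^iA_{j'l'}(0)$ with $i\ge1$ and $l'\le l-i$. In particular, $A_{jl}$ is a polynomial. From $G_k=e^{-pX(t_k)}\cG_0(t_k)$ and \eqref{Gt},
$$
e^{-pX(t_k)}A_j(t_k,p)=\oint q^jG_k\,dq,
$$
and this is bounded for $|p|\le p_0$, uniformly in $k$.

We claim that every $A_{jl}$ is constant. This is clear if all $A_{jl}(0)$ vanish. Otherwise choose $A_{jl}(0)\ne0$ with $l$ minimal. Then $A_{jl}$ is constant, $A_{j,l+1}$ is affine, and the coefficient of $p^{l+1}$ shows that $A_{j,l+1}(t_k)-X(t_k)A_{jl}$ is bounded. As $X(t_k)=o(t_k)$, the sequence $X(t_k)$ must be bounded. Then all the polynomials are bounded along $t_k$, so they are constant.

The function that plays the role of $G_k$ for $\phi^h$ is $G_k^h=e^{-pX(t_k)}(\cG_0(t_k+h)-\cG_0(t_k))$. We have just shown that $\oint q^jG_k^h\,dq=0$ for all $j\ge0$. So the Cauchy integral extends $G_k^h$ from a neighborhood of the circle to $\{|p|<p_0,\ |q-1|<\frac1{10}\}$, with a uniform bound. For $p\ne0$, the function $\re P(p,\cdot)$ is harmonic, so each component of $\{\re P\neq0\}$ in the disc reaches the circle. The extension therefore agrees with \eqref{Gdef}, and $(0,1)$ is regular.

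\smallskip
\noindent\emph{Step 3. $K(\phi^h)=\R^2$.}
We use the symmetrizing variables of Gr\"unrock \& Herr \cite{GH}. Let $e_\pm=\frac12(1,\pm\sqrt3)$, and write $[p_1,p_2]$ for $\zeta=p_1e_++p_2e_-$. With $f(w)=w^3-w$ and $a_i=\re p_i$,
$$
2P=f(p_1)+f(p_2),\qquad|\re\zeta|^2=a_1^2-a_1a_2+a_2^2,\qquad\Gamma=\{a_1,a_2>0\}.
$$
For $\omega\in\R$ and $|s|<1/\sqrt3$, let $w_\omega(s)=s+i\beta$, where $\beta$ is the real root of $\beta(1-3s^2+\beta^2)=-\omega$. Then
$$
f(w_\omega(s))=i\omega-\ell_\omega(s),\qquad\ell_\omega(s)=s-s^3+3s\beta^2 .
$$
The function $\ell_\omega$ is odd and strictly increasing. Also $f'(w_\omega(s))\ne0$, so $\nabla P\ne0$ whenever $p_2=w_\omega(s)$.

We first show that the points $[1,w_\omega(0)]$ are regular. For $\omega=0$ this point is $e_+$. The real unit circle joins it to points arbitrarily near $(0,1)$, so Step 2 and Claim 1 apply. For $\omega\ne0$ we have $\sup\ell_\omega>\max_{[0,1]}(r-r^3)$. So we can consider the path
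$$
[r,w_\omega(-s)],\qquad\ell_\omega(s)=r-r^3,\qquad0\le r\le1,
$$
on which $2P=i\omega$. It starts at a point with $\re\zeta=0$. Since $s-s^3\le r-r^3$, we have $s\le r$ and $(r-s)(1-r^2-rs-s^2)\ge0$. Together with $3s^2<1$, this gives $|\re\zeta|\le1$. By \eqref{disc} the path lies in $\mathcal T$, and Claim 1 applies.

Next let $\re P(\zeta)=0$, with $a_1>0$ and $0<a_2<1/\sqrt3$. Then $p_2=w_\omega(a_2)$ for some $\omega$, and $\re f(p_1)>0$. So $p_1$ lies in the convex set
$$
\Omega=\{s+i\beta:\ s>0,\ s^2-3\beta^2\ge1\}.
$$
On $\Omega$ we have $\re f'>0$, so $f$ is injective there. Being proper, $f$ maps $\Omega$ homeomorphically onto the closed right half-plane. We now move $\zeta$ while keeping $P$ fixed. First let $p_2=w_\omega(s)$ with $s$ decreasing to $0$. Then $f(p_1)$ moves horizontally to the imaginary axis, and $\re p_1$ decreases because $\re(1/f')>0$. Then move $p_1$ along $\partial\Omega$ to $1$, with $p_2\in i\R$. We arrive at one of the points treated above, and $\re\zeta$ has stayed in the parallelogram $[0,a_1]e_++[0,a_2]e_-$. So $\zeta$ is regular whenever this parallelogram lies in $\operatorname{int}K(F)$.

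Let $\kappa=\min(\delta/4,1/2)$, so that $[\kappa,\kappa]\in K(\phi^h)$. If $[A,\kappa]\in K(\phi^h)$ with $A>0$, then the parallelogram with corner $[A+\kappa,\kappa]$ lies in $\operatorname{int}K(F)$ by \eqref{gain}. Claim 2 then gives $[A+\kappa,\kappa]\in K(\phi^h)$. Thus $K(\phi^h)$ contains a ray parallel to $e_+$. The argument is symmetric under $q\mapsto-q$ and $\zeta\mapsto-\zeta$, so convexity gives $K(\phi^h)=\R^2$.

\smallskip
\noindent\emph{Step 4. Conclusion.}
Let $\phi=\phi^h$. The integral $\int W\,dx$ is independent of time, so $\int\phi\,dx=0$. Hence $\Phi=\int_{-\infty}^x\phi\,dx'$ satisfies $\|e^{by}\Phi_k(t)\|_2\lesssim\|e^{by+|x|}\phi_k(t)\|_2$ for every $b$. Translate $y$ so that the line $y=R$ becomes $y=0$. Let $\vartheta_k(t)$ equal $1$ on $[0,t_k]$, with support in $[-1,t_k+1]$ and $|\vartheta_k'|\le2$. The function $w=\vartheta_k\chi\phi$ solves
$$
w_{yy}+(\partial_x^{-1}\partial_t+\partial_x^2-1)w+Vw=\vartheta_k'\chi\Phi+\vartheta_k(2\chi'\phi_y+\chi''\phi).
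$$
By Step 3, \eqref{loc} and \eqref{Vb}, Lemma \ref{L:carl} applies with a small $\nu$. It gives
$$
\|\gamma^2e^\varphi w\|_2^2\le C_A+C(t_k+2)e^{2\varphi(1)},
$$
with constants independent of $k$. On $y\ge2$ we have $\gamma^2e^\varphi\gtrsim e^{\varphi(1)+A/2}$. Divide by $t_k$, let $k\to\infty$, and then let $A\to\infty$. In the original coordinates, with $y_0=R+2$, we obtain
$$
\frac1{t_k}\int_0^{t_k}\int_{y>y_0}|\phi^h|^2\to0 .
$$
Enumerate the rationals $h_j\in(0,1]$. The means over $[0,t_k]$ of the bounded function $\sum_j2^{-j}\int_{y>y_0}|\phi^{h_j}|^2$ tend to zero. So for each $n$ its integral over some interval $[\tau_n-n,\tau_n+n]$ is at most $1/n$.
\end{proof}

\section{Completion of the proof of Proposition \ref{P:bubble}}\label{S:bubble}

\begin{lemma}[value of the traveling mass]
We have $M_*=M(Q)$.
\end{lemma}

\begin{proof}
The unit shift on $\mathcal K$ has an ergodic invariant probability measure. By Birkhoff's theorem, $X(t)/t$ converges almost surely, as $t\to\pm\infty$, to a constant $c_*$. Property (1) gives $c_*>0$. By Egorov's theorem the convergence is uniform on a set of positive measure. By Poincar\'e recurrence, some $(U,X)$ in that set returns to it at times $t_k\to\infty$.

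Rescaling all elements of $\mathcal K$, we may assume that $c_*=1$. Then $W=U(t,x+t,y)$ is localized along $X(t)-t$, and Prop.~\ref{P:rigid} applies. Let $\tilde U$ be a limit in $\mathcal K$ of the shifts of $U$ by $\tau_n$, and let $\tilde W=\tilde U(t,x+t,y)$. Then $\tilde W(t+h)=\tilde W(t)$ in $y>y_0$ for rational $h\in(0,1]$.

By property (3), $\tilde W$ is bounded in $H^1$ on some time interval. Since $H^1\subset L^\infty_xL^4_y$, Lemma \ref{L:UC} applies there to $\tilde W(t+h)-\tilde W(t)$ for small rational $h$. So on this interval $\tilde W$ equals a fixed function $g\in H^1$, with $M(g)=M_*$ and $-\Delta g+g=g^3$.

If $g_\pm\ne0$, then $\int g_\pm^4=\|g_\pm\|_{H^1}^2$ and \eqref{GN} give $\int g_\pm^4\ge2M(Q)$. On the other hand, the Pohozaev identity gives $\int g^4=2M_*<4M(Q)$. So $g$ has one sign, and it is a translate of $\pm Q$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{P:bubble}]
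Take any sequence of times tending to $T$, and let $v_n=N^{-1}u(\bar z+N^{-1}z)$ at these times. A subsequence converges weakly in $H^1$ to some $f$. Lemma \ref{L:ball} and $M_*=M(Q)$ give $1-\frac\mu2\le m(f)\le1$. By the Brezis-Lieb lemma,
$$
0>N^{-2}E(u)=E(f)+E(v_n-f)+o(1),\qquad m(v_n-f)\le1-\mu\quad\text{for large }n .
$$
By \eqref{GN}, it follows that $\|\nabla(v_n-f)\|_2\to0$, $N\to\infty$ and $E(f)=0$. So $f$ is a rescaled translate of $\pm Q$, and the sign is $+$ by \eqref{sign}. Since $M(f)=M_*$, \eqref{Mstar} gives $\|v_n-f\|_{L^2(x>-rN)}\to0$ for every $r$.

Thus suitable rescaled translates of $u(t)$ converge to $Q$ in $\dot H^1\cap L^4$ as $t\nearrow T$. The three orthogonality conditions are continuous on $L^4$, and the matrix pairing $\Lambda Q,Q_x,Q_y$ with $Q^3,Q_x,Q_y$ is diagonal and invertible. The implicit function theorem gives $C^1$ parameters with the stated properties.
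\end{proof}

\section{Linear Liouville property and space-time bounds for the remainder}\label{S:local}

The next lemma is a variant of the linear Liouville theorem of \cite{FHRY}. The derivation of $\la w,Q\ra=0$ is taken from there, while Prop.~\ref{P:rigid} replaces the virial estimate.

\begin{lemma}[linear Liouville property]\label{L:liou}
Let $w\perp Q^3,Q_x,Q_y$ solve
\begin{equation}\label{weq}
\partial_sw=\partial_x\cL w+\alpha\Lambda Q+\beta\cdot\nabla Q,\qquad s\in\R,
\end{equation}
with $\alpha,\beta\in L^2_{\rm loc}$, and assume that
\begin{equation}\label{wb}
\int_\R(1+|s|)^{-3/2}\int e^{|x|/16}(w^2+|\nabla w|^2)\,dz\,ds<\infty .
\end{equation}
Then $w=0$.
\end{lemma}

\begin{proof}
By the orthogonality conditions, $\alpha$ and $\beta$ are pairings of $w$ with fixed Schwartz functions. So $\partial_sw+\partial_x(\Delta-1)w=g$, where $\|e^{a\cdot z}g\|_{H^k}\lesssim\|w\|_{H^{k+1}}$ for $|a|\le\frac12$. We use exponential weights as in Pego \& Weinstein \cite{PW}. By \eqref{ReP}, the free group $\mathcal U$ satisfies
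\begin{equation}\label{smooth}
\|e^{a\cdot z}\mathcal U(s)f\|_{H^{k+l}}\lesssim|s|^{-l/2}e^{-c|s|}\|e^{a\cdot z}f\|_{H^k},\qquad a\in\pm\Gamma,\ |a|<1,\ \pm s>0 .
\end{equation}
Duhamel's formula with $a=(\pm\frac1{32},0)$ and $l=\frac32$ gains half a derivative at each iteration. Hence $w\in C(\R;H^k)$ for all $k$.

By \eqref{weq}, $\la w,Q\ra$ is constant and $\frac d{ds}\la w,\int_0^x\Lambda Q\,dx'\ra=2\la w,Q\ra$. Linear growth is excluded by \eqref{wb}, so $\la w,Q\ra=0$. Therefore $\la\cL w,w\ra$ is constant. Suppose $w\ne0$. Then $\|w(s)\|_{H^1}\sim1$.

By \eqref{wb} and \eqref{smooth}, we may start Duhamel's formula at $s=-\infty$ or at $s=+\infty$. It follows that $e^{a\cdot z}w(s)$ is bounded in $H^{3/2}$ for each $a\in\pm\Gamma$ with $|a|\le\frac12$. So $w$ is localized along $X\equiv0$, and its orbit is precompact in $H^1$. All limits of time translates of $w$ are nonzero solutions with the same properties.

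Choose $A(s)$, $B(s)$ with $A'=\alpha$ and $B'=\beta-(2A,0)$. Then $W_0=w-A\Lambda Q-B\cdot\nabla Q$ solves $\partial_sW_0=\partial_x\cL W_0$. Fix $\ell>0$. Since $A'$ is bounded and $B'$ has bounded increments over intervals of length $\ell$, the function
$$
W=W_0(s+\ell)-2W_0(s)+W_0(s-\ell)
$$
is localized along $0$. By Prop.~\ref{P:rigid} and Lemma \ref{L:UC}, some limit of translates of $W$ is independent of $s$. Project onto $\{Q^3,\nabla Q\}^\perp$ along the span of $\Lambda Q,\nabla Q$. The corresponding limit of translates of $w$ then has a constant second difference. Being bounded, it is $\ell$-periodic.

Doing this with $\ell=1$ and then with $\ell=\sqrt2$, we obtain a nonzero localized solution $w$ of \eqref{weq} that is independent of $s$. Integrating the equation against $1$ and $y$ gives $\alpha=\beta_2=0$. Then $\cL w=-\beta_1Q$, so $w$ lies in the span of $\Lambda Q,\nabla Q$. Orthogonality forces $w=0$, a contradiction.
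\end{proof}

We return to the solution of Prop.~\ref{P:bubble}, and from now on we suppose that $T=\infty$. With $ds=\lambda^{-3}dt$, $\alpha=\lambda_s/\lambda$ and $\beta=(x_s/\lambda-1,\,y_s/\lambda)$,
\begin{equation}\label{epeq}
\partial_s\epsilon=\partial_x(\cL\epsilon-3Q\epsilon^2-\epsilon^3)+\alpha\Lambda(Q+\epsilon)+\beta\cdot\nabla(Q+\epsilon).
\end{equation}
Let $\vartheta(x)=\frac2\pi\arctan e^{x/8}$, and for $r\in\mathbb Z$ set
$$
b(s)=\|e^{-|z|/4}\epsilon\|_2,\qquad D_r(s)=\int\vartheta'(x-r)(\epsilon^2+|\nabla\epsilon|^2).
$$
As $s\to\infty$ we have $b+\|\epsilon\|_4\to0$ and $m(\epsilon)\to1-2\mu$. Also $b^2\lesssim D_0$. Differentiating the orthogonality conditions gives $|\alpha|+|\beta|\lesssim b$. All time integrals below start at a fixed large time.

\begin{lemma}[space-time bounds]\label{L:st}
We have $\displaystyle\int^\infty\big(D_0+\lambda\|\epsilon\|_{L^2(0<x<4/\lambda)}^2\big)\,ds<\infty$.
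\end{lemma}

\begin{proof}
For a bounded weight $\Psi(s,x)$, \eqref{epeq} gives
\begin{align*}
\frac d{ds}\int\Psi\epsilon^2={}&-\int\Psi_x\big(3\epsilon_x^2+\epsilon_y^2+(1+\beta_1)\epsilon^2-\tfrac32\epsilon^4\big)+\int(\Psi_{xxx}+\Psi_s-\alpha x\Psi_x)\epsilon^2\\
&+2\int\Psi\epsilon(\alpha\Lambda Q+\beta\cdot\nabla Q)+\int(3\Psi_xQ^2-6\Psi QQ_x)\epsilon^2+\int(4\Psi_xQ-2\Psi Q_x)\epsilon^3 .
\end{align*}
Suppose that $|\Psi_{xx}|+|\Psi_{xxx}|\le\frac14\Psi_x$ and $|\Psi|+\Psi_x\le Ae^{|x|/8}$. The quartic term is absorbed, since $\int\Psi_x\epsilon^4\le\|\epsilon\|_4^2\|\Psi_x^{1/2}\epsilon\|_4^2$. The cubic term is $O(Ab\|\epsilon\|_4D_0^{1/2})$. So for large $s$,
\begin{equation}\label{kato}
\frac d{ds}\int\Psi\epsilon^2+\frac12\int\Psi_x(\epsilon^2+|\nabla\epsilon|^2)\le\int(\Psi_s-\alpha x\Psi_x)\epsilon^2+CA\big(b^2+o(1)D_0\big).
\end{equation}
By H\"older's inequality,
\begin{equation}\label{drift}
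|\alpha|\int(1+|x|)\vartheta'(x-r)\epsilon^2\le C_rbD_r^{3/4}\le\tfrac18D_r+C_rb^4 .
\end{equation}
Take $\Psi=\vartheta(x-r)$ for $r\ge0$ and $\Psi=\vartheta(x-r)-1$ for $r<0$, so that $A\lesssim e^{-|r|/8}$. Treating $r=0$ first and using $b\to0$, we get
\begin{equation}\label{Dr}
\int^SD_r\,ds\le C_r+Ce^{-|r|/8}\int^Sb^2\,ds .
\end{equation}

Suppose that $\int^\infty b^2\,ds=\infty$. For fixed $n$ and large integers $i$, let
$$
\mathcal D_n(i)=\sum_{|r|\le n}e^{|r|/16}\int_{-n}^n(1+|s|)^{-3/2}D_r(i+s)\,ds .
$$
By \eqref{Dr}, $\sum_{i\le S}\mathcal D_n(i)\le C_n+C_0\int^Sb^2$, with $C_0$ independent of $n$. So there are integers $s_n\ge2n$ with
$$
\mathcal D_n(s_n)<2C_0b_n^2,\qquad\text{where }b_n^2=\int_{s_n}^{s_n+1}b^2\,ds .
$$
A subsequence of $w_n=\epsilon(s_n+s)/b_n$ converges weakly to a function $w$ satisfying \eqref{wb}. The coefficients $\alpha(s_n+s)/b_n$ and $\beta(s_n+s)/b_n$ are bounded in $L^2_{\rm loc}$. The nonlinear terms of \eqref{epeq}, divided by $b_n$, tend to zero in distributions. So $w$ solves \eqref{weq}. By the Aubin-Lions lemma, $w_n\to w$ in $L^2_{\rm loc}(\R^3)$. Since $\int_{|z|>R}e^{-|z|/2}\epsilon^2\lesssim e^{-3R/8}D_0$, we obtain $\int_0^1\|e^{-|z|/4}w\|_2^2\,ds=1$. This contradicts Lemma \ref{L:liou}. Hence $b^2$ is integrable, and so is $D_0$ by \eqref{Dr}.

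Finally, use \eqref{kato} with $\Psi=1-e^{-\lambda\Theta(x)}$, where $\Theta=8\log(1+e^{x/8})$. This weight is admissible for small $\lambda$, and $\Psi_x\gtrsim\lambda$ for $0<x<4/\lambda$. Moreover,
$$
|\Psi_s-\alpha x\Psi_x|\le|\alpha|\lambda|\Theta-x\Theta'|\lesssim|\alpha|(1+|x|)\vartheta'(x).
$$
By \eqref{drift}, the right side of \eqref{kato} is $O(D_0)$. Integration completes the proof.
\end{proof}

\section{Completion of the proof of Proposition \ref{P:finite}}

We continue to suppose that $T=\infty$. Let $\Sigma(t)=\{3<x-x(t)<4\}$, in the original variables.

\begin{lemma}[$H^1$ smoothing ahead of the bubble]\label{L:ahead}
As $t\to\infty$, $\displaystyle\int^t\lambda^{-2}\|u\|_{H^1(\Sigma)}^2\,dt'=o(t)$.
\end{lemma}

\begin{proof}
We have $x'(t)\sim\lambda^{-2}$, and the mass of $u$ in $x>x(t)+1$ tends to zero. So Lemma \ref{L:outer} applies there with $\theta=0$ and $X=x(t)$. Use \eqref{O1} with $\omega$ supported in $[1,6]$ and positive on $[2,5]$. This gives
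$$
\int^t\int_{2<x-x(t')<5}\big(\lambda^{-2}u^2+|\nabla u|^2\big)=o(t).
$$
Now use \eqref{O2} and \eqref{O3} with $\omega$ supported in $[2,5]$ and positive on $[3,4]$.
\end{proof}

Let $\chi$ be smooth, equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$. Define
$$
\rho(x,y)=\int_{-\infty}^x\Lambda Q(x',y)\,dx',\qquad\rho_\lambda=\chi(\lambda x)\rho,\qquad J=\la\epsilon,\rho_\lambda\ra .
$$
The function $\rho$, its derivatives and $\Lambda\rho$ are $O(e^{-(|y|+x_-)/2})$. We have $\la\nabla Q,\rho\ra=0$ and
$$
\kappa_0=\la\Lambda Q,\rho\ra=\frac12\int\Big(\int\Lambda Q\,dx\Big)^2dy>0,
$$
because $\int\Lambda Q=-\int Q\neq0$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Y}
Y=\int_{x<4/\lambda}e^{-(|y|+x_-)/2}|\epsilon|\lesssim b+\lambda^{-1/2}\|\epsilon\|_{L^2(0<x<4/\lambda)} .
\end{equation}
In particular $|J|\lesssim Y$, and $\lambda J$ is bounded.

We differentiate $J$ using \eqref{epeq}. The time derivative of $\chi(\lambda x)$ cancels the term in which $\Lambda$ falls on $\chi(\lambda x)$, and we obtain
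\begin{align*}
J_s={}&-\la\epsilon,\cL\partial_x\rho_\lambda\ra+\la3Q\epsilon^2+\epsilon^3,\partial_x\rho_\lambda\ra+\la\alpha\Lambda Q+\beta\cdot\nabla Q,\rho_\lambda\ra\\
&-\alpha\la\epsilon,\chi(\lambda x)\Lambda\rho\ra-\la\epsilon,\beta\cdot\nabla\rho_\lambda\ra .
\end{align*}
The second line is $O(bY)$, and the third term is $\kappa_0\alpha+O(e^{-1/\lambda})$. In the first two terms, write $\partial_x\rho_\lambda=\chi(\lambda x)\Lambda Q+\lambda\chi'(\lambda x)\rho$. The first part contributes $2\la\epsilon,Q\ra+O(D_0+e^{-1/\lambda})$. Since $\sup_x\|\epsilon\|_{L^2_y}\lesssim\|\epsilon\|_{H^1}\lesssim1$, the contribution of the second part is at most
$$
C\lambda\int_{3/\lambda}^{4/\lambda}\sup_y|\epsilon|\,dx\lesssim\lambda\int_{x(t)+3}^{x(t)+4}\sup_y|u|\,dx+e^{-1/\lambda}\lesssim\lambda\|u\|_{H^1(\Sigma)}+e^{-1/\lambda}.
$$
Therefore
\begin{equation}\label{Js}
J_s=2\la\epsilon,Q\ra+\kappa_0\alpha+O\big(D_0+bY+\lambda\|u\|_{H^1(\Sigma)}+e^{-1/\lambda}\big).
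\end{equation}

Conservation of energy gives
$$
\lambda^2E(u)=E(Q+\epsilon)=-\la\epsilon,Q\ra+E(\epsilon)+O(D_0).
$$
Since $m(\epsilon)<1$, we have $E(\epsilon)\ge0$, and so $\la\epsilon,Q\ra\ge\lambda^2|E(u)|-CD_0$. Multiply \eqref{Js} by $\lambda$, and use \eqref{Y} and $|\lambda_sJ|\lesssim\lambda bY$. We get
$$
\frac d{ds}(\lambda J-\kappa_0\lambda)\ge2|E(u)|\lambda^3-C\Big(D_0+\lambda\|\epsilon\|_{L^2(0<x<4/\lambda)}^2+\lambda^2\|u\|_{H^1(\Sigma)}+\lambda^4\Big).
$$
Integrate this inequality, recalling that $dt=\lambda^3ds$ and that $\lambda J-\kappa_0\lambda$ is bounded. By Lemma \ref{L:st},
$$
2|E(u)|\,t\le C+C\int^t\lambda^{-1}\|u\|_{H^1(\Sigma)}\,dt'+C\int^t\lambda\,dt' .
$$
The first integral is $o(t)$ by Lemma \ref{L:ahead} and the Cauchy-Schwarz inequality. The second is $o(t)$ because $\lambda\to0$. This contradicts $E(u)<0$. Hence $T<\infty$, which proves Prop.~\ref{P:finite} and Theorem \ref{T:main}. \qed

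\end{document}
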